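\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Ind}{Ind}
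\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sqp}{sq}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Counting algebraic tori over number fields by Artin conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any number field and let $n\le 3$. We prove that the number of $n$-dimensional tori over $k$ whose Artin conductor has norm at most $X$ is $XP(\log X)+O(X^{1-\delta})$, where $P$ is a polynomial of degree $n-1$ and $\delta>0$. In arbitrary dimension $n$, we prove Malle's conjecture for tori over $k$, with a power saving, for every finite subgroup of $\GL_n(\Z)$ which contains a reflection and has no irreducible rational constituent of dimension greater than $3$. This covers every group which is expected to contribute to the two highest terms in the count of $n$-dimensional tori. All results are unconditional.
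\end{abstract}
\maketitle

\section{Introduction}

\subsection{Counting number fields by discriminant and by conductor}

Fix a number field $k$, with absolute Galois group $G_k$. For an extension $F/k$, let $\fd_F$ be the relative discriminant and $D_F=\N\fd_F$ its absolute norm. We write $C_m$, $D_m$ and $S_m$ for the cyclic, dihedral and symmetric groups of orders $m$, $2m$ and $m!$.

Malle \cite{Mal04} predicted an asymptotic formula $cX^{1/a}(\log X)^{b-1}$ for the number of extensions with a given Galois group and $D_F\le X$. For $S_3$, $S_4$ and $S_5$ this is known by \cite{DH71,DW88,Bha05,Bha10,BSW15}. Ellenberg and Venkatesh \cite{EV05} asked the same question with the discriminant replaced by the Artin conductor of a faithful representation.

Altu\u{g}, Shankar, Varma and Wilson \cite{ASVW21} answered it over $\Q$ for the two-dimensional representation of $D_4$, and Friedrichsen \cite{Fri21} found the secondary term; see also \cite{AB26}. The group $D_6$ is harder, since it involves the average of the $6$-torsion $h_6(D)$ in class groups of quadratic fields. Chan, Koymans, Pagano and Sofos \cite{CKPS} showed that $\sum_{|D|\le X}h_6(D)\ll X\log X$. Koymans, Lemke Oliver, Sofos and Thorne \cite{KLST25} then obtained the leading term of this sum and counted Galois $D_6$-extensions of $\Q$ by discriminant. Their error terms save less than one power of $\log X$. The obstacle is the level of distribution of cubic discriminants, which is $X^{1/2-\ve}$ in \cite{BTT24} and $X^{1/2}(\log X)^{-5}$ in \cite{KLST25}.

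\subsection{Counting algebraic tori by Artin conductor}

An $n$-dimensional torus $T$ over $k$ is determined by the representation $\rho_T:G_k\to\GL_n(\Z)$ on its character lattice. Let $C(T)$ be the norm of the Artin conductor of $\rho_T$. Let $N^{\tor}_{k,n}(X)$ count the isomorphism classes of such tori with $C(T)\le X$. For a finite group $H\le\GL_n(\Z)$, let $N^{\tor}_{k,n}(X;H)$ count those for which the image of $\rho_T$ is conjugate to $H$.

An element $h\in H$ is a \emph{reflection} if $\rank(h-1)=1$. Let $b_1(H)$ be the number of conjugacy classes of reflections in $H$. Reflections have order $2$. So, in the notation of Lee \cite{Lee21a}, we have $a(H)=1$ exactly when $b_1(H)\ge1$, and in that case $b(H)=b_1(H)$. For $k=\Q$, the first statement below is \cite[Conjecture 1.1]{Lee21a}. The second is the case $a(H)=1$ of Malle's conjecture for tori \cite[Conjecture 1.2]{Lee21a}.

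\begin{conjecture}\label{conj}
\begin{enumerate}
\item $N^{\tor}_{k,n}(X)\sim c_{k,n}X(\log X)^{n-1}$ for some $c_{k,n}>0$.
\item If $H$ contains a reflection, then $N^{\tor}_{k,n}(X;H)\sim c_{k,H}X(\log X)^{b_1(H)-1}$ for some $c_{k,H}>0$.
\end{enumerate}
\end{conjecture}

The main theorem of \cite{Lee21a} gives
\[
X\log X\ll N^{\tor}_{\Q,2}(X)\ll_\ve X^{1+\frac{\log2+\ve}{\log\log X}},
\]
and the upper bound $X(\log X)^{1+\ve}$ under the Cohen--Lenstra heuristics. The one group for which no asymptotic is obtained there is $H_{12,A}\cong D_6$. Inserting the bound of \cite{CKPS} in Lee's argument gives $N^{\tor}_{\Q,2}(X)\ll X\log X$. Lee also proved $N^{\tor}_{\Q,3}(X)\ll_\ve X^{1+\ve}$ in \cite{Lee21b}, and gave an upper bound for general $n$ in \cite{Lee26}.

\subsection{Main results and outline}

We prove Conjecture \ref{conj}(1) for $n\le3$ over every number field, with all lower powers of $\log X$ and a power saving.

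\begin{theorem}\label{thmA}
(Theorem \ref{thm:total}) Let $k$ be a number field and $1\le n\le3$. There are $\delta>0$ and a polynomial $P_{k,n}$ of degree $n-1$ such that
\[
N^{\tor}_{k,n}(X)=XP_{k,n}(\log X)+O(X^{1-\delta}).
\]
For $n\ge4$, a formula of the same shape holds for the number of tori whose simple isogeny factors all have dimension at most $3$.
\end{theorem}

This follows from a result on individual groups. Call a finite group $H\le\GL_n(\Q)$ \emph{admissible} if every irreducible constituent of the $\Q[H]$-module $\Q^n$ has dimension at most $3$.

\begin{theorem}\label{thmB}
(Theorem \ref{thm:main}) Let $k$ be a number field, let $n\ge1$, and let $H\le\GL_n(\Z)$ be admissible. There are $\delta>0$ and a polynomial $P_{k,H}$ such that
\[
N^{\tor}_{k,n}(X;H)=XP_{k,H}(\log X)+O(X^{1-\delta}).
\]
If $H$ contains a reflection, then $P_{k,H}$ has degree exactly $b_1(H)-1$. Otherwise $P_{k,H}=0$.
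\end{theorem}

For example, $N^{\tor}_{k,2}(X;H_{12,A})=c_1X\log X+c_0X+O(X^{1-\delta})$ with $c_1>0$. In any dimension, every group with $b_1(H)\ge n-1$ is admissible (Remark \ref{rmk}). We do not prove Conjecture \ref{conj}(1) for $n\ge4$. What remains is an upper bound for tori with a simple factor of dimension at least $4$. We also do not compute $\delta$ or the coefficients of the polynomials.

The main analytic step is Theorem \ref{thm:fields}(2), a level of distribution $X^{1/2+\delta}$ for discriminants of cubic extensions of $k$. Binary cubic forms with a prescribed double root modulo $\fq$ form a symplectic lattice up to scaling. These lattices lie on closed orbits of the maximal subgroup $\mathrm{Sym}^3\SL_2$ of $\Sp_4$, and such orbits equidistribute at a polynomial rate by a theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV20}. To deduce a lattice point count we must control lattices with short vectors. This general scheme is that of Eskin, Margulis and Mozes \cite{EMM98}.

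Several other ideas come from earlier work. The symmetry between the two classes of reflections in $D_4$ and $D_6$ is exploited in \cite{ASVW21,KLST25}. Our geometry of numbers is an adelic form of that in \cite{Bha05,Bha14,BSW15}. Counting extensions fibre by fibre over a quotient group is developed in \cite{ALWW25}.

Section \ref{sec:pre} contains group theory and four counting lemmas. Section \ref{sec:cubic} counts cubic and quartic extensions of $k$. Section \ref{sec:quad} counts quadratic characters of varying extensions of $k$. The main theorems are proved in Section \ref{sec:tori}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Let $\cO$ be the ring of integers of $k$, let $\hO=\prod_\fp\cO_\fp$, and let $\bA=k_\infty\times\bA_f$ be the adele ring. Implied constants may depend on $k$, $n$ and $\ve$. The letters $A$ and $\delta$ denote positive constants which are independent of $\ve$ and of all varying data. From one occurrence to the next, $A$ may increase and $\delta$ may decrease.

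The ideals $\fm,\fq,\fr,\fs$ are always squarefree. The letter $\fe$ denotes a squarefree ideal divisible by all primes above $6$, and $E=\N\fe$. We write $\omega(\fa)$ for the number of primes dividing $\fa$, and $\sqp(\fa)$ for the product of the primes whose square divides $\fa$.

For $t>0$, let $\underline t$ be the idele of norm $t$ which equals $t^{1/[k:\Q]}$ at infinite places and $1$ elsewhere. The \emph{box of size $B$} in $k^j$ consists of the points whose coordinates have all conjugates at most $B^{1/[k:\Q]}$ in absolute value. For $j=1$ it contains $O(1+B/\N\fa)$ points of any coset of an ideal $\fa$.

\subsection{Tori and finite matrix groups}\label{sub:groups}

Let $H\le\GL_n(\Q)$ be finite. For a continuous homomorphism $\rho:G_k\to H$, let $\ff(\rho)$ be its Artin conductor and $C(\rho)=\N\ff(\rho)$. Let $S(X;H)$ be the number of surjective $\rho$ with $C(\rho)\le X$. If $H\le\GL_n(\Z)$, its normalizer in $\GL_n(\Z)$ modulo its centralizer is a finite group, of order $e_H$ say. This group acts freely on the surjections, so
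\begin{equation}\label{eq:sur}
N^{\tor}_{k,n}(X;H)=S(X;H)/e_H .
\end{equation}

Up to conjugacy, the irreducible finite subgroups of $\GL_m(\Q)$ with $m\le3$ are the following (see \cite{Tah71}).
\begin{align*}
m=1:&\quad 1,\ C_2;\\
m=2:&\quad C_3,\ C_4,\ C_6,\ S_3,\ D_4=C_2\wr S_2,\ D_6=S_3\times\{\pm1\};\\
m=3:&\quad A_4,\ S_4,\ S_4^+,\ C_2\wr C_3,\ C_2\wr S_3=S_4\times\{\pm1\}.
\end{align*}
Here $S_d$ acts by its standard representation, $S_4^+$ is the rotation group of the cube, and wreath products act by signed permutations. All five groups with $m=3$ lie in $C_2\wr S_3$ and permute the axes transitively.

If $H$ is in this list and $W\ne1$ is a normal subgroup generated by reflections, then up to conjugacy one of the following holds.
\begin{enumerate}
\item[(I)] $H=C_2\wr\Gamma$ with $\Gamma\le S_m$ transitive, and $W=C_2^m$.
\item[(II)] $H=S_d$ or $S_d\times\{\pm1\}$ with $d\in\{3,4\}$, and $W=S_d$.
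\item[(III)] $H=W$ is one of $D_4$, $D_6$, $C_2\wr S_3$.
\end{enumerate}
The reflections in $W$ form one $H$-conjugacy class in cases (I) and (II), and two classes in case (III). For $D_4$ and $D_6$, the two classes are exchanged by an element of $\GL_2(\Q)$ normalizing $H$, namely multiplication by $1+i$ on $\Q(i)$ or by $\sqrt{-3}$ on $\Q(\sqrt{-3})$.

An admissible group is solvable, and its order has no prime factor above $3$. So $\rho$ is tame at every $\fp\nmid6$, and there $v_\fp(\ff(\rho))=\rank(h-1)$ for a generator $h$ of the image of inertia. At all primes the exponent of $\ff(\rho)$ is bounded in terms of $k$ and $n$.

\subsection{Counting lemmas}

Consider a family of multisets of real numbers $\ge1$, each with a parameter $Z\ge2$. We say that they have an \emph{expansion of order $b$} if their counting functions satisfy
\[
N(X)=XP(\log X)+O(Z^AX^{1-\delta})\qquad(X\ge1)
\]
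uniformly, where $P$ has degree less than $b$ and coefficients $O(Z^A)$. The bound on the coefficients is automatic if $N(2)\ll Z^A$. For $b\ge1$, the coefficient of degree $b-1$ is nonnegative, and we call it the \emph{top coefficient}. Multiplying all elements by a number between $1$ and $Z^A$ preserves the existence of an expansion.

\begin{lemma}\label{lem:prod}
If $\cS_1,\cS_2$ have expansions of orders $b_1,b_2\ge1$, then the multiset of products $\cS_1\cS_2$ has one of order $b_1+b_2$. Its top coefficient is positive if those of $\cS_1$ and $\cS_2$ are.
\end{lemma}

\begin{proof}
Write $N_i=M_i+R_i$, where $M_i(X)=XP_i(\log X)$ for $X\ge1$ and $M_i(X)=0$ for $X<1$. Expand the Stieltjes convolution $N_1*N_2$. The term $M_1*M_2$ has the required form, with top coefficient a positive multiple of the product of the two given ones. Next,
\[
(M_1*R_2)(X)=P_1(0)R_2(X)+X\int_1^XR_2(u)\,(P_1+P_1')\Big(\log\frac Xu\Big)\frac{du}{u^2}.
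\]
Extending the integral to infinity gives $X$ times a polynomial in $\log X$ of degree less than $b_1$, with error $O(Z^AX^{1-\delta})$. The term $R_1*M_2$ is similar. Finally $R_1*R_2\ll Z^AX^{1-\delta/2+\ve}$ by the hyperbola method.
\end{proof}

The next lemma allows us to apply the hyperbola method without evaluating any main term.

\begin{lemma}\label{lem:two}
Fix $0<\theta<\theta'$ with $\theta\le1$. For a multiset of pairs $(q,r)$ of positive integers, let $M(Q,R)$ count the pairs with $q\le Q$ and $r\le R$. Suppose that $M(2,2)\ll Z^A$, and that there are functions $\alpha,\beta$ such that for $Q,R\ge1$,
\begin{align}
M(Q,R)&=\alpha(Q)QR+O(Z^A(QR)^{1-\delta})\quad\text{if }R\ge Q^\theta,\label{eq:r1}\\
M(Q,R)&=\beta(R)QR+O(Z^A(QR)^{1-\delta})\quad\text{if }R\le Q^{\theta'}.\label{eq:r2}
\end{align}
Then $\alpha(Q)=c+O(Z^AQ^{-\delta})$ for some $c$, and the products $qr$ have an expansion of order $2$ with top coefficient $c$.
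\end{lemma}

\begin{proof}
If $2\le Q\le Q'\le Q^{\theta'/\theta}$, comparing both $\alpha(Q)$ and $\alpha(Q')$ with $\beta(Q^{\theta'})$ gives $\alpha(Q)-\alpha(Q')\ll Z^AQ^{-\delta}$. Also $\alpha\ll Z^A$ on $[1,2]$. Hence $\alpha(Q)=c+O(Z^AQ^{-\delta})$ with $c\ll Z^A$. Taking $Q=R^{1/\theta}$ gives $\beta(R)=c+O(Z^AR^{-\delta})$. The function $Q\alpha(Q)=\lim_{R\to\infty}M(Q,R)/R$ is nondecreasing, and so is $R\beta(R)$.

Write $X=Q_0R_0$ with $R_0=Q_0^\theta$. Cut $(1,Q_0]$ into intervals $(Q,Q']$ with a common ratio satisfying $Q'/Q-1\asymp X^{-\delta/2}$. On each interval, the condition $qr\le X$ lies between $r\le X/Q'$ and $r\le X/Q$. Apply \eqref{eq:r1} to each interval and to $q=1$, and sum by parts. Using the monotonicity to replace the sum by an integral, we get
\[
\#\{q\le Q_0,\ qr\le X\}=X\alpha(Q_0)+X\int_1^{Q_0}\alpha(t)\frac{dt}t+O(Z^AX^{1-\delta/2+\ve}).
\]
In the same way \eqref{eq:r2} counts the pairs with $r\le R_0$. Add the two counts and subtract $M(Q_0,R_0)$. With a power saving, the result is
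\[
cX\log X+X\Big(c+\int_1^\infty(\alpha(t)+\beta(t)-2c)\frac{dt}t\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\cS=\bigsqcup_j\cS_j$, where the $\cS_j$ have expansions of order $b$ with parameters $Z_j$. Suppose that $\#\{j:Z_j\le M\}\ll M^A$ and $\sum_{Z_j>M}N_j(X)\ll X^{1+\ve}M^{-\delta}$ for all $M,X\ge1$. Then $\cS$ has an expansion of order $b$. If $b\geq 1$, its top coefficient is the sum of those of the $\cS_j$.
\end{lemma}

\begin{proof}
Let $P^{(M)}$ be the sum of the polynomials $P_j$ with $M<Z_j\le2M$. Then
\[
P^{(M)}(\log X)\ll X^\ve M^{-\delta}+M^{2A}X^{-\delta}.
\]
For a large constant $B$, this is $O(M^{-\delta/2})$ throughout $M^B\le X\le2M^B$. By interpolation, the coefficients of $P^{(M)}$ are $O(M^{-\delta/3})$. So $P=\sum_{i\ge0}P^{(2^i)}$ converges, and
\[
N(X)=XP(\log X)+O(M^{2A}X^{1-\delta}+X^{1+\ve}M^{-\delta/3})
\]
whenever $M$ is a power of $2$. Take $M$ to be about a small power of $X$.
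\end{proof}

Call a multiset $\mathcal A$ of ideals of $\cO$ \emph{well distributed} if, for all $X,M\ge1$ and all $\fm$,
\begin{align}
\#\{\fa\in\mathcal A:\N\fa\le X,\ \fm\mid\fa\}&\ll X^{1+\ve}\N\fm^{-\delta},\label{eq:w1}\\
\#\{\fa\in\mathcal A:\N\fa\le X,\ \N\sqp(\fa)>M\}&\ll X^{1+\ve}M^{-\delta}.\label{eq:w2}
\end{align}
The set of all ideals is well distributed, and so is any multiset with counting function $O(X^{1-\delta})$. The property passes to submultisets and finite unions. It also survives multiplying the multiplicities by $O(\N\fa^\ve)$, and changing the exponents at finitely many fixed primes by bounded amounts.

\begin{lemma}\label{lem:wd}
If $\mathcal A_1$ and $\mathcal A_2$ are well distributed, then so is $\mathcal A_1\mathcal A_2$.
\end{lemma}

\begin{proof}
Restrict $\N\fa_1$ and $\N\fa_2$ to dyadic ranges. For \eqref{eq:w1}, sum over the factorizations $\fm=\fm_1\fm_2$ with $\fm_i\mid\fa_i$. For \eqref{eq:w2}, note that $\sqp(\fa_1\fa_2)$ divides $\sqp(\fa_1)\sqp(\fa_2)\fm$, where $\fm$ is the product of the common primes of $\fa_1$ and $\fa_2$. The only new case is $\N\fm>M^{1/3}$. There we choose $\fa_1$, then $\fm\mid\fa_1$ in $O(X^\ve)$ ways, and apply \eqref{eq:w1} to $\fa_2$.
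\end{proof}

\section{Counting cubic and quartic extensions}\label{sec:cubic}

Let $d\in\{3,4\}$, and let $\Sigma$ be a choice of an \'etale $k_v$-algebra of degree $d$ for each $v\mid\fe\infty$. Consider the isomorphism classes of degree $d$ extensions $F/k$ with Galois group $S_d$, with completions $\Sigma$, and with $\fd_F$ squarefree away from $\fe$. For $\fq$ prime to $\fe$, let $N_d(X;\Sigma,\fq)$ count those with $\fq\mid\fd_F$ and $D_F\le X$. This section proves the following result.

\begin{theorem}\label{thm:fields}
\begin{enumerate}
\item For $d=3,4$ we have $N_d(X;\Sigma,1)=c(\Sigma,1)X+O(E^AX^{1-\delta})$, with $c(\Sigma,1)>0$.
\item For $d=3$ there are constants $c(\Sigma,\fq)\gg_{\fe}\N\fq^{-1-\ve}$ such that
\[
\sum_{\substack{\N\fq\le X^{1/2+\delta}\\(\fq,\fe)=1}}\ \sup_{0<X'\le X}\big|N_3(X';\Sigma,\fq)-c(\Sigma,\fq)X'\big|\ll E^AX^{1-\delta}.
\]
\end{enumerate}
\end{theorem}

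\subsection{Orders and lattice points}

For $d=3$, let $V$ be the space of binary cubic forms, on which $G=\GL_2$ acts by $(gx)(u,v)=x((u,v)g)/\det g$. For $d=4$, let $V$ be the space of pairs of ternary quadratic forms, with the natural action of
\[
G=\{(g_2,g_3)\in\GL_2\times\GL_3:\det g_2\det g_3=1\}.
\]
Put $\nu=\dim V=\dim G$. The discriminant $\Delta$ is an absolutely irreducible polynomial of degree $\nu$, and $\Delta(gx)=\det(g|V)\Delta(x)$.

We use the standard parametrizations \cite{WY92,GGS02,Bha04,Woo11,OD16}. Over a field of characteristic zero, the orbits with $\Delta\ne0$ correspond to \'etale algebras of degree $d$. Over $\cO_\fp$, the orbits correspond to algebras of rank $d$, equipped with a cubic resolvent if $d=4$. These correspondences respect discriminants and base change, and identify stabilizers with automorphism groups. A Gorenstein quartic algebra, in particular a maximal order, has exactly one resolvent.

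Call $x\in V(k)$ \emph{generic} if its algebra is a field with Galois group $S_d$. Such points have trivial stabilizer in $G(k)$. By an \emph{order} $\fo$ we mean a $G(k)$-orbit of pairs $(x,g)$, where $x$ is generic, $g\in G(\bA_f)/G(\hO)$ and $g^{-1}x\in V(\hO)$. Equivalently, $\fo$ is an $\cO$-order in such a field, with local resolvents if $d=4$. Its discriminant $\fd_\fo$ is the ideal generated by $\Delta(g^{-1}x)$, and $D_\fo=\N\fd_\fo$. A $G(\hO)$-invariant function $\phi$ on $V(\hO)$ defines a function on orders. We extend $\phi$ by zero to $V(\bA_f)$.

Let $G(\bA)^1$ and $G(k_\infty)^1$ be the kernels of $|\det(g|V)|$. Give $[G]=G(k)\backslash G(\bA)^1$ its invariant probability measure. Normalize the measures on $V(\bA_f)$ and $V(\bA)$ so that $V(\hO)$ and $V(\bA)/V(k)$ have volume $1$.

Fix an open orbit $V^\circ\subset V(k_\infty)$. Sums over $\fo$ will run over the orders of this archimedean type. Fix a nonzero smooth function $\Theta\ge0$ on $V^\circ$ which is invariant under the scalars $\underline t$ and has compact support modulo them. The integral of $\Theta(g^{-1}y)$ over $g\in G(k_\infty)^1$ does not depend on $y\in V^\circ$. For a smooth function $w$ with values in $[0,1]$ and support in $[1/2,4]$, put
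\[
\Phi_\infty(y)=w(|\Delta(y)|)\Theta(y),\qquad \lambda=\underline{X^{1/\nu}}.
\]
After scaling $\Theta$ by a constant, unfolding and the product formula give
\begin{equation}\label{eq:unfold}
\sum_\fo\phi(\fo)w(D_\fo/X)=\int_{[G]}\sum_{x\text{ generic}}(\Phi_\infty\otimes\phi)(\lambda^{-1}g^{-1}x)\,dg.
\end{equation}
By homogeneity, $\int\Phi_\infty=c_\infty\int w$ with $c_\infty>0$ independent of $w$. Note that $\Phi_\infty$ vanishes on $\Delta=0$.

By reduction theory, $[G]$ is covered by elements $g=ag_0$. Here $g_0$ lies in a fixed compact set, which we take to be right $G(\hO)$-invariant. The element $a$ is diagonal and archimedean, and it multiplies each coordinate of $V$ by $\underline z$ for a weight $z$, as follows.
\begin{itemize}
\item For $d=3$ there is one parameter $s\ge1$. The weights are $s^{-3},s^{-1},s,s^3$, and the measure is $\ll s^{-2}d^\times s$.
\item For $d=4$ there are parameters $t,s_1,s_2\ge1$. Put $(u_1,u_2,u_3)=(s_1^{-2}s_2^{-1},s_1s_2^{-1},s_1s_2^2)$. The coefficients $a_{ij}$ and $b_{ij}$ of the two forms have weights $t^{-1}u_iu_j$ and $tu_iu_j$. The measure is $\ll t^{-2}s_1^{-6}s_2^{-6}d^\times t\,d^\times s_1\,d^\times s_2$.
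\end{itemize}
Let $[G]_Y$ be the part covered with all parameters at most $Y$. It is right $G(\hO)$-invariant, and its complement has measure $O(1/Y)$. We always represent its points in this way. Then there is a fixed integer $L_0$, divisible by $6$, with the following properties for $g\in[G]_Y$. We have $g_\fp\in G(\cO_\fp)$ for $\fp\nmid L_0$. Moreover, every $x\in V(k)$ with $(\Phi_\infty\otimes\phi)(\lambda^{-1}g^{-1}x)\ne0$ lies in $L_0^{-1}V(\cO)$ and in a box of size
\begin{equation}\label{eq:box}
B\asymp Y^AX^{1/\nu}.
\end{equation}

\begin{lemma}\label{lem:cusp}
If $0\le\phi\le1$, then the complement of $[G]_Y$ contributes $O(X/Y)$ to \eqref{eq:unfold}. There are $O(X)$ orders with $D_\fo\le X$.
\end{lemma}

\begin{proof}
A coordinate of weight $z$ takes $O(1+L)$ values, where $L=X^{1/\nu}z$, and it vanishes unless $L\gg1$. The product of all the $L$ is $X$. For $d=3$, the first coefficient of a generic form is nonzero. So the integrand is $O(X)$.

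For $d=4$, the conics of a generic pair have no common rational point, and the first conic is nonsingular. So none of
\[
(a_{11},b_{11}),\qquad(a_{11},a_{12},a_{13}),\qquad(a_{11},a_{12},a_{22})
\]
vanishes. If the integrand is nonzero, it follows that $L\gg1$ for $b_{11},a_{13},a_{22}$, and hence for every coordinate other than $a_{11},a_{12}$. Since $L(a_{13})^2L(a_{22})=(X^{1/12}/t)^3$, we also get $t\ll X^{1/12}$. Therefore $L(a_{11})^{-1}\ll s_1^4s_2^2$ and $L(a_{12})^{-1}\ll s_1s_2^2$, and the integrand is $O(Xs_1^5s_2^4)$. Both assertions follow by integration.
\end{proof}

\begin{lemma}\label{lem:tail}
The discriminants of orders form a well distributed multiset.
\end{lemma}

\begin{proof}
We follow the geometric sieve of \cite{Bha14}. It suffices to consider $X\le D_\fo\le2X$ and $\N\fm,M\le2X$. We may enlarge $L_0$ and ignore the primes dividing it. Choose coordinates $(x_1,x')$ on $V$ in which $\Delta$ has degree $\nu$ in $x_1$, with leading coefficient dividing $L_0$. For fixed $x'$, the number of $x_1$ in the box \eqref{eq:box} with $\fm\mid\Delta(x)$ is
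\begin{equation}\label{eq:line}
\ll\nu^{\omega(\fm)}(1+B/\N\fm).
\end{equation}
By \eqref{eq:unfold} and Lemma \ref{lem:cusp}, the count in \eqref{eq:w1} is $\ll X/Y+Y^AX^{1+\ve}(X^{-1/\nu}+\N\fm^{-1})$. Take $Y$ to be a small power of $\N\fm$.

We turn to \eqref{eq:w2}. Over an algebraically closed field $K$ of characteristic zero, a general point of $\Delta=0$ has algebra $K[t]/(t^2)\times K^{d-2}$. Spreading out, we find $\Delta_1\in\Z[V]$, coprime to $\Delta$, such that this holds at all points with $\Delta=0\ne\Delta_1$ in every characteristic not dividing $L_0$. Write $\sqp(\fd_\fo)=\fs_1\fs_2$, where $\fs_2$ collects the primes at which the geometric fibre of $\fo$ has this form.

Suppose that $\N\fs_1>M^{1/2}$. The ideal $\fs_1$ divides the resultant of $\Delta$ and $\Delta_1$ with respect to $x_1$, which is a nonzero polynomial in $x'$. It vanishes at $O(B^{\nu-2})$ values of $x'$. Every other value leaves $O(B^\ve)$ choices of $\fs_1$, and then \eqref{eq:line} applies. We conclude as before.

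Suppose that $\N\fs_2>M^{1/2}$. For $\fp\mid\fs_2$, the ring $\fo_\fp$ is the product of an \'etale algebra and $\cO_\fp[t]/(t^2-u)$, where $\fp^2\mid u$. Dividing $t$ by a uniformizer at each such prime gives an order $\fo'$ with $D_{\fo'}=D_\fo/\N\fs_2^2$. At these primes both rings are Gorenstein, and $\fo_\fp$ is the preimage of one of the $O(1)$ subalgebras of $\fo'/\fp\fo'$. So the number of these $\fo$ is $\ll\sum_{\N\fs>M^{1/2}}X\N\fs^{-2+\ve}$.
\end{proof}

Say that $(w,\phi)$ has \emph{complexity $Z$} if $w^{(j)}\ll_jZ^j$ for all $j$, if $0\le\phi\le1$, and if $\phi$ is periodic modulo a positive integer at most $Z$.

\begin{proposition}\label{prop:smooth}
If $(w,\phi)$ has complexity $Z$, then
\[
\sum_\fo\phi(\fo)w(D_\fo/X)=c_\infty X\int w\int\phi+O(Z^AX^{1-\delta}).
\]
\end{proposition}

\begin{proof}
Let $g\in[G]_Y$. Taken over all $x\in V(k)$, the sum in \eqref{eq:unfold} is a Riemann sum on each residue class. It therefore equals $X\int\Phi_\infty\int\phi+O((YZ)^AX^{1-\delta})$. The nongeneric points form a thin set. By Cohen's theorem \cite[\S13.1]{Ser97}, only $O(B^{\nu-1/2+\ve})$ of them lie in $L_0^{-1}V(\cO)$ and in the box of size $B$. Now apply Lemma \ref{lem:cusp} with $Y$ a small power of $X$.
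\end{proof}

\subsection{Symplectic lattices}

In this subsection and the next, $d=3$. Write $x=x_0u^3+x_1u^2v+x_2uv^2+x_3v^3$ and
\[
\langle x,y\rangle=3x_0y_3-x_1y_2+x_2y_1-3x_3y_0 .
\]
Let $\Sp\subset\GSp$ be the isometry and similitude groups of this form. An element $g\in G$ acts as a similitude with multiplier $\det g$. The map $J(z)=\mathrm{diag}(1,1,z,z)$ is a similitude with multiplier $z$. As an $\SL_2$-module, $\mathfrak{sp}_4=\mathfrak{sl}_2\oplus\mathrm{Sym}^6$, and the image of $\SL_2$ is its own normalizer. So this image is a maximal subgroup of $\Sp$ over $\bar k$.

Put $\|y\|=\prod_v\max_i|y_i|_v$, with normalized absolute values. On $V(k)\setminus\{0\}$ this is the projective height. For $h\in\GSp(\bA)$ define
\[
\ell(h)=|\det h|^{1/4}\min_{0\ne x\in V(k)}\|h^{-1}x\| .
\]
This function is invariant under scalars and under $\GSp(k)$ on the left. It changes by a bounded factor under right multiplication by elements of a compact set.

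Let $\mathcal K\subset V(\bA)$ be a fixed compact set, and put $U=|\det h|^{1/4}$. Then
\begin{equation}\label{eq:mink}
\#\{x\in V(k):h^{-1}x\in\mathcal K\}\ll\min\big\{(1+U)^4\ell(h)^{-2},\ (U+\ell(h)^{-1})^4\big\}.
\end{equation}
Indeed, scale the $\cO$-lattice defined by $h$ to covolume $1$, and let $\ell_1\le\dots\le\ell_4$ be the $[k:\Q]$-th powers of its successive minima over $k$. Then $\ell_1\asymp\ell(h)$. The form $\langle\,,\rangle$ identifies this lattice with its dual up to bounded distortion, so $\ell_i\ell_{5-i}\asymp1$ by Mahler's transference theorem. The count is $\ll\prod_i(1+U/\ell_i)\asymp\prod_i(\ell_i+U)$, which gives both bounds.

Give $[\Sp]=\Sp(k)\backslash\Sp(\bA)$ and $[\SL_2]=\SL_2(k)\backslash\SL_2(\bA)$ their invariant probability measures. The mean value formula of Siegel and Weil \cite{Wei82} states that
\begin{equation}\label{eq:mean}
\int_{[\Sp]}\sum_{x\ne0}\Phi(y^{-1}x)\,dy=\int_{V(\bA)}\Phi .
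\end{equation}
In particular, the set $\{\ell\le t\}$ in $[\Sp]$ has measure $O(t^4)$. We also need the following special case of \cite[Theorem 1.5]{EMMV20}.

\begin{proposition}\label{prop:emmv}
Fix an open, relatively compact neighbourhood $\Omega$ of $1$ in $\Sp(\bA)$. Let $\iota:\SL_2\to\Sp$ be an embedding over $k$ whose image is maximal over $\bar k$, and let $h_1\in\Sp(\bA)$. Let $\mathcal V^{-1}$ be the Haar measure of $\{h\in\SL_2(\bA):h_1^{-1}\iota(h)h_1\in\Omega\}$. Then, uniformly in $\iota$, $h_1$ and $f\in C_c^\infty([\Sp])$,
\[
\int_{[\SL_2]}f(\iota(h)h_1)\,dh=\int_{[\Sp]}f+O(\mathcal V^{-\delta}\,\mathrm{Sob}(f)).
\]
\end{proposition}

Here $\mathrm{Sob}$ is the adelic Sobolev norm of \cite[Appendix A]{EMMV20}. It involves a bounded number of archimedean derivatives, with weights polynomial in the level and in the height in the cusp. Suppose that $f$ is invariant under the principal congruence subgroup of level $L$ and is supported where $\ell\gg1/T$. Then $\mathrm{Sob}(f)$ is $O((LT)^A)$ times the supremum of the derivatives of $f$ of order at most $A$.

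\subsection{Moduli beyond the square root}

For $y\in V(\hO)$, let $\Psi_\fp(y)$ be the number of points of $\mathbb P^1(\cO/\fp)$ at which $y\bmod\fp$ vanishes to order at least $2$. Put
\[
\Psi_\fq=\prod_{\fp\mid\fq}\Psi_\fp,\qquad\Psi=\sum_\fq\Psi_\fq,\qquad\sigma(\fq)=\prod_{\fp\mid\fq}(\N\fp+1).
\]
If $y\not\equiv0\bmod\fp$, then $\Psi_\fp(y)$ is the indicator of $\fp\mid\Delta(y)$. Hence $\Psi(\fo)\ll D_\fo^\ve\N\fc$, where $\fc$ is the content of the corresponding form. Dividing the form by its content divides $D_\fo$ by $\N\fc^4$. So Lemma \ref{lem:cusp} gives
\begin{equation}\label{eq:psi}
\sum_{D_\fo\le X}\Psi(\fo)^2\ll X^{1+\ve}.
\end{equation}

\begin{proposition}\label{prop:level}
If $(w,\phi)$ has complexity $Z$, then
\[
\sum_{\N\fq\le ZX^{1/2}}\Big|\sum_\fo\Psi_\fq(\fo)\phi(\fo)w(D_\fo/X)-c_\infty X\int w\int\Psi_\fq\phi\Big|\ll Z^AX^{1-\delta}.
\]
\end{proposition}

\begin{proof}
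We may assume that $Z\le X$. Proposition \ref{prop:smooth}, applied to $\Psi_\fq\phi/\sigma(\fq)$, handles $\N\fq\le X^{\delta_0}$ for a small fixed $\delta_0>0$. So we restrict to $Q<\N\fq\le2Q$ with $X^{\delta_0}\le Q\le ZX^{1/2}$. Put $U=X^{1/4}Q^{-1/2}$. Then
\begin{equation}\label{eq:size}
Q^2(1+U)^4\ll Z^2X,\qquad\sum_\fq\sigma(\fq)\ll Q^{2+\ve}.
\end{equation}

Let $\varpi_\fq$ be an idele which is a fixed uniformizer at each $\fp\mid\fq$ and $1$ elsewhere, and put $\gamma_\fq=J(\varpi_\fq)$. Then $\Lambda_\fq=\gamma_\fq V(\hO)$ consists of the forms divisible by $u^2$ modulo $\fq$, and
\[
\Psi_\fq(y)=\sigma(\fq)\int_{G(\hO)}\mathbf 1_{\Lambda_\fq}(\kappa^{-1}y)\,d\kappa
\]
for the probability measure $d\kappa$. Define
\[
\Phi_\fq=\Phi_\infty\otimes(\phi\mathbf 1_{\Lambda_\fq}),\qquad\vartheta_\fq(g)=\sum_{x\in V(k)}\Phi_\fq(\lambda^{-1}g^{-1}x)=\vartheta^{\gen}_\fq(g)+\vartheta'_\fq(g),
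\]
where $\vartheta_\fq^{\gen}$ is the contribution of the generic $x$. By \eqref{eq:unfold}, we must bound
\begin{equation}\label{eq:goal}
\sum_\fq\sigma(\fq)\Big|\int_{[G]}\vartheta^{\gen}_\fq-X\int\Phi_\fq\Big|.
\end{equation}

Let $2\le Y,T\le X$ be parameters. Convolve the indicator of $\{\ell\ge1/T\}$ on the right with a fixed bump function on $\GSp(k_\infty)$. This gives a function $0\le\xi\le1$ with bounded derivatives, such that $\xi=0$ unless $\ell\gg1/T$, and $\xi=1$ unless $\ell\ll1/T$. Put $\xi_\fq(g)=\xi(g\gamma_\fq)$. We treat in turn the three terms of
\[
\vartheta_\fq^{\gen}=\xi_\fq\vartheta_\fq-\xi_\fq\vartheta'_\fq+(1-\xi_\fq)\vartheta_\fq^{\gen}.
\]

\emph{Step 1: the main term.} The integral over $[G]$ is an average of integrals over the sets $[\SL_2]g_z$, where $g_z=\mathrm{diag}(1,z)$ and $|z|=1$. Fix $z$ and $\fq$, and put $U_\fq=X^{1/4}\N\fq^{-1/2}$. The multiplier of $\lambda g_z\gamma_\fq$ has norm $U_\fq^2$. So we can write
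\[
\lambda g_z\gamma_\fq=J(z_0)\,h_1\,J(z_1)\,\underline{U_\fq},
\]
with $z_0\in k^\times$, $h_1\in\Sp(\bA)$, and $z_1$ in a fixed compact set of ideles of norm $1$. Put $\iota(h)=J(z_0)^{-1}hJ(z_0)$ and $\Phi^*(y)=\Phi_\fq(\gamma_\fq y)$, and define
\[
f(y)=\xi(yJ(z_1))\sum_{x\in V(k)}\Phi^*\big(\underline{U_\fq}^{-1}J(z_1)^{-1}y^{-1}x\big)\qquad(y\in[\Sp]).
\]
Then $(\xi_\fq\vartheta_\fq)(hg_z)=f(\iota(h)h_1)$ for $h\in\SL_2(\bA)$.

The finite part of $\Phi^*$ is supported on $V(\hO)$ and has the same period as $\phi$. So $f$ has level $O(Z)$, independently of $\fq$. Differentiating the sum in $y$ amounts to applying linear vector fields to $\Phi_\infty$. By \eqref{eq:mink}, the derivatives of $f$ of order $j$ are $O_j(Z^jT^2(1+U)^4)$. Hence $\mathrm{Sob}(f)\ll(ZT)^A(1+U)^4$.

We claim that $\mathcal V\gg Q$. Suppose that $h_1^{-1}\iota(h)h_1\in\Omega$, and put $h'=g_z^{-1}hg_z$. Then $\gamma_\fq^{-1}h'\gamma_\fq$ lies in a fixed compact subset of $\Sp(\bA)$. So $h'$ is bounded at a fixed finite set of places, and it preserves $\Lambda_\fq$ at every other prime $\fp$. At such a prime, let $h'$ send $u$ to $c_1u+c_2v$ and $v$ to $c_3u+c_4v$. The images of $u^3$ and $\varpi_\fq v^3$ lie in $\Lambda_\fq$. This forces all $c_i$ to be integral, and $c_2\in\fp$ if $\fp\mid\fq$. Thus $h'$ lies in a set of measure $O(1/\sigma(\fq))$. Conjugation by $g_z$ preserves the Haar measure of $\SL_2(\bA)$, and the claim follows.

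Without the factor $\xi$, the integral of $f$ over $[\Sp]$ would be $U_\fq^4\int\Phi^*=X\int\Phi_\fq$, by \eqref{eq:mean}. Removing this factor costs $O((1+U)^4T^{-2})$, by \eqref{eq:mink} and the bound $O(t^4)$ for the measure of $\{\ell\le t\}$. Proposition \ref{prop:emmv} and \eqref{eq:size} now give
\begin{equation}\label{eq:s1}
\sum_\fq\sigma(\fq)\Big|\int_{[G]}\xi_\fq\vartheta_\fq-X\int\Phi_\fq\Big|\ll Z^AX^{1+\ve}(T^{-2}+T^AQ^{-\delta}).
\end{equation}

\emph{Step 2: nongeneric forms.} Outside $[G]_{T^4}$ we use $\xi_\fq\vartheta'_\fq\ll(1+U)^4T^2$. On $[G]_{T^4}$ we drop $\xi_\fq$, average over $G(\hO)$ and sum over $\fq$. This leaves a sum of $\Psi(g_f^{-1}x)$ over nongeneric $x$ with $\Delta(x)\ne0$ in a box of size $B\asymp T^AX^{1/4}$. There are $O(B^{7/2+\ve})$ such $x$. The sum of $\Psi(g_f^{-1}x)^2$ over them is $O(B^{4+\ve})$, since $O((B/\N\fc)^4)$ nonzero points of the box have content divisible by $\fc$. By Cauchy--Schwarz,
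\begin{equation}\label{eq:s2}
\sum_\fq\sigma(\fq)\int_{[G]}\xi_\fq\vartheta'_\fq\ll Z^2X^{1+\ve}(T^{-2}+T^AX^{-1/16}).
\end{equation}

\emph{Step 3: lattices with a short vector.} We show that
\begin{equation}\label{eq:s3}
\sum_\fq\sigma(\fq)\int_{[G]}(1-\xi_\fq)\vartheta^{\gen}_\fq\ll Z^2X^{1+\ve}(Y^{-1/2}+Y^AT^{-2}).
\end{equation}
Outside $[G]_Y$, drop $1-\xi_\fq$, average over $G(\hO)$ and sum over $\fq$. Cauchy--Schwarz, Lemma \ref{lem:cusp} and \eqref{eq:psi} bound the result by $O(X^{1+\ve}Y^{-1/2})$.

Now let $g\in[G]_Y$. For $x\ne0$ we have $Y^{-A}\|x\|\ll\|g^{-1}x\|\ll Y^A\|x\|$. Write $\fq=\fc\fq'$, where $\fq'$ is the product of the primes $\fp\mid\fq$ at which a primitive multiple of $g_\fp^{-1}x$ is divisible by $u^2$ modulo $\fp$. A computation at each prime gives
\begin{equation}\label{eq:norm}
\|\gamma_\fq^{-1}g^{-1}x\|=\N\fc\,\|g^{-1}x\|.
\end{equation}
For $t\ll1$, put
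\[
\mathcal M_4(t)=\sum_\fq\sigma(\fq)\vol\big\{\kappa\in G(\hO):\|(g\kappa\gamma_\fq)^{-1}x\|\le t\N\fq^{1/2}\text{ for some $x$ with }\Delta(x)\ne0\big\}.
\]
Define $\mathcal M_2(t)$ in the same way, using $x\ne0$ with $\Delta(x)=0$. We claim that
\begin{equation}\label{eq:short}
\mathcal M_j(t)\ll X^\ve Y^AQ^2t^j\qquad(j=2,4).
\end{equation}
Apply \eqref{eq:norm} to $g\kappa$. The point $[x]\in\mathbb P(V)(k)$ has height $O(B_\fc)$, where $B_\fc=Y^AtQ^{1/2}/\N\fc$. Given $[x]$, $\fc$ and $\fq'$, the relevant $\kappa$ have measure at most $1/\sigma(\fq')$, because a nonzero cubic form has at most one multiple root.

There are $O(B_\fc^4)$ points $[x]$. If $\Delta(x)\ne0$, then $\fq'$ divides the discriminant of a primitive multiple of $g_f^{-1}x$. This ideal has norm $O(Q^2)$, which leaves $O(X^\ve)$ choices of $\fq'$. If $\Delta(x)=0$, then $x=l^2l'$ for linear forms $l,l'$ over $k$, and $\|x\|\asymp\|l\|^2\|l'\|$. There are $\ll\sum_{[l]}(B_\fc/\|l\|^2)^2\ll B_\fc^2$ such points, and $O(Q/\N\fc)$ choices of $\fq'$. Summing over $\fc$ with weight $\sigma(\fc)$ proves \eqref{eq:short}.

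Wherever $\xi_\fq\ne1$ we have $\ell:=\ell(g\gamma_\fq)\ll1/T$. Suppose first that the minimum defining $\ell$ is attained at a form with $\Delta\ne0$. By \eqref{eq:mink} and \eqref{eq:short}, the range $t/2<\ell\le t$ contributes $\ll X^\ve Y^AQ^2(1+U)^4t^2$. The sum over dyadic $t\ll1/T$ is acceptable in \eqref{eq:s3}.

Suppose instead that the minimum is attained at $x=l^2l'$, and that $\vartheta^{\gen}_\fq(g)\ne0$. Then some generic $y$ satisfies $\|\gamma_\fq^{-1}g^{-1}y\|\ll X^{1/4}$. The multiples of $l^2$ form a Lagrangian plane which does not contain $y$. So $\langle y,x'\rangle\ne0$ for $x'=l^2u$ or $x'=l^2v$. The ideal $\fc$ in \eqref{eq:norm} is the same for $x$ and $x'$, since it depends only on $l$. Also $\|x'\|\ll\|x\|$. Hence $\|\gamma_\fq^{-1}g^{-1}x'\|\ll Y^A\ell Q^{1/2}$. The multiplier of $g\gamma_\fq$ has norm $\N\fq^{-1}$, so the product formula gives
\[
1=|\langle y,x'\rangle|\ll Q^{-1}\cdot X^{1/4}\cdot Y^A\ell Q^{1/2}=Y^AU\ell .
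\]
The second bound in \eqref{eq:mink} now yields $\vartheta_\fq(g)\ll Y^AU^4$. By \eqref{eq:short} with $j=2$, these lattices contribute $O(X^{1+\ve}Y^AT^{-2})$. This proves \eqref{eq:s3}.

Finally take $T$ to be a small power of $X$, and $Y$ a small power of $T$. Since $Q\ge X^{\delta_0}$, the estimates \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:s3} bound \eqref{eq:goal} by $O(Z^AX^{1-\delta})$.
\end{proof}

\subsection{From orders to fields}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
We prove (2). The proof of (1) is the same, with $\fq=1$ only, with $\Psi$ replaced by $1$, and with Proposition \ref{prop:smooth} in place of Proposition \ref{prop:level}.

Choose $V^\circ$ according to $\Sigma$. Let $\phi_\Sigma$ be the indicator of the points which give the maximal order of the prescribed algebra at each $\fp\mid\fe$. At each such prime, this condition defines one compact open $G(\cO_\fp)$-orbit. The Jacobian of the orbit map at $x$ is a fixed nonzero multiple of $\Delta(x)$, and $v_\fp(\Delta(x))\le3$ if $\fp\nmid6$. By Hensel's lemma, the orbit is periodic modulo $\fp^7$ for all $\fp$ outside a fixed finite set. So $\phi_\Sigma$ has period $O(E^A)$.

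For $\fs$ prime to $\fe$, put $\phi_\fs=\phi_\Sigma\mathbf 1_{\fs^2\mid\Delta}$. Then $\sum_\fs\mu(\fs)\phi_\fs\Psi_\fq$ is the indicator of the maximal orders of the fields we wish to count. Define
\begin{align*}
c(\Sigma,\fq)&=c_\infty\sum_\fs\mu(\fs)\int\phi_\fs\Psi_\fq\\
&=c_\infty\int\phi_\Sigma\cdot\prod_{\fp\mid\fq}\vol\{v_\fp(\Delta)=1\}\prod_{\fp\nmid\fe\fq}\vol\{v_\fp(\Delta)\le1\}.
\end{align*}
All the factors are positive. The set $\{\fp^2\mid\Delta\}$ has volume $O(\N\fp^{-2})$, even when weighted by $\Psi_\fp$, and $\int\Psi_\fp=(\N\fp+1)/\N\fp^2$. Hence
\[
\N\fq^{-1-\ve}\ll_\fe c(\Sigma,\fq)\ll\N\fq^{-1+\ve}.
\]

Truncate the sums over $\fs$ at $\N\fs\le M$. After summing over $\N\fq\le ZX^{1/2}$, this changes the main terms by $O(Z^\ve X^{1+\ve}M^{-1/2})$. It changes the counts by
\[
\ll X^\ve\sum_{\substack{D_\fo\le4X\\\N\sqp(\fd_\fo)>M}}\Psi(\fo)\ll X^{1+\ve}M^{-\delta},
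\]
by Cauchy--Schwarz, \eqref{eq:psi} and Lemma \ref{lem:tail}. Apply Proposition \ref{prop:level} to each remaining $\fs$, with $M$ a small power of $X$. Whenever $w^{(j)}\ll_jZ^j$, we obtain
\begin{equation}\label{eq:smf}
\sum_{\N\fq\le ZX^{1/2}}\Big|\sum_{F:\ \fq\mid\fd_F}w(D_F/X)-c(\Sigma,\fq)X\int w\Big|\ll(EZ)^AX^{1-\delta}.
\end{equation}

To remove $w$, cut $(0,X]$ into $L$ equal intervals. The first contributes $O(X^{1+\ve}/L)$ after summing over $\fq$. Bound the indicator of each other interval above and below by smooth functions which differ on a set of length $O(X/L^3)$. Apply \eqref{eq:smf} at the left endpoint, with $Z=L^3$. This covers all $\N\fq\le LX^{1/2}$. By monotonicity, passing from the endpoints to arbitrary $X'$ costs $\sum_\fq c(\Sigma,\fq)X/L$. The total error is $O((EL)^AX^{1-\delta}+X^{1+\ve}/L)$. Take $L$ to be about a small power of $X$.
\end{proof}

\section{Counting quadratic characters}\label{sec:quad}

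Let $F/k$ be an extension of degree at most $3$. Quadratic characters are allowed to be trivial. Let $h(F)$ be the number of quadratic characters of $G_F$ unramified outside $6\infty$. Then $h(F)\ll|\mathrm{Cl}_F[2]|$. For an ideal $\fa$ of $\cO$, at most $8^{\omega(\fa)}h(F)$ quadratic characters are unramified outside $6\fa\infty$.

\begin{lemma}\label{lem:h}
The ideals $\fd_F$ with $[F:k]\le3$, taken with multiplicity $h(F)$, are well distributed.
\end{lemma}

\begin{proof}
By class field theory there are $O(\N\fd^\ve)$ abelian $F$ with a given discriminant $\fd$. For quadratic $F$, genus theory gives $h(F)\ll D_F^\ve$. For cyclic cubic $F$ the ideal $\fd_F$ is a square, and $h(F)\ll D_F^{1/2-\delta}$ by \cite[Theorem 1.1]{BSTTTZ20}. So these fields have counting function $O(X^{1-\delta})$, even with multiplicity.

Let $F$ be a noncyclic cubic extension, and let $\psi$ be counted by $h(F)$. Twisting by the corestriction of $\psi$, which is one of $h(k)$ characters of $G_k$, we may assume that $\psi$ has trivial corestriction. If $\psi\ne1$, then $\Ind_F^k\psi$ is the standard representation of an $S_4$-quartic extension $K/k$ with cubic resolvent $F$. The field $K$ determines $(F,\psi)$, and $\fd_K=\fd_F$ away from $6$. Now apply Lemma \ref{lem:tail}, with $d=4$ if $\psi\ne1$ and with $d=3$ if $\psi=1$.
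\end{proof}

Suppose that $\fd_F$ is squarefree away from $\fe$, and let $\fq$ be its part prime to $\fe$. Let $\Xi$ be a set of quadratic characters of $\prod_{v\mid\fe\infty}(F\otimes k_v)^\times$. Consider the quadratic characters $\chi$ of $G_F$ whose local components lie in $\Xi$ and for which $\ff(\Ind_F^k\chi)=\fd_F\N_{F/k}\ff(\chi)$ is squarefree away from $\fe$. Write its part prime to $\fe$ as $\fq\fr$. Let $N_F(R)$ count the $\chi$ with $\N\fr\le R$.

\begin{proposition}\label{prop:quad}
There are constants $c_F=c_F(\fe,\Xi)\ge0$, with $c_F\gg_\fe\N\fq^{-\ve}$ when $\Xi\ne\emptyset$, such that the following hold for $Q,R\ge1$.
\begin{enumerate}
\item If $\N\fq\le R^{4/3}$, then $N_F(R)=c_FR+O(E^Ah(F)R^{1-\delta})$.
\item Summing over the noncyclic cubic $F$ with $\N\fq\le Q$, with any choice of $\Xi$ for each $F$, we have
\[
\sum_F|N_F(R)-c_FR|\ll E^AQ^{1+\ve}R^{1-\delta}.
\]
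\end{enumerate}
\end{proposition}

\begin{proof}
We use Poisson summation for $H^1(F,\mu_2)$, which is its own annihilator in the restricted product of the local groups; compare \cite{CDO02,FLN18}. Give each local point mass $1/2$. At a prime $\mathfrak P\nmid\fe$, the indicator of the unramified classes is its own Fourier transform. The transform of the indicator of the ramified classes is supported on the unramified $\psi$, where it equals $\psi(\mathfrak P)$. Applying this to each $\fr$ separately, we obtain
\[
\sum_\chi\N\fr^{-s}=\sum_\psi b_\psi\prod_{\fp\nmid\fe\fq}\Big(1+\N\fp^{-s}\sum_{\N_{F/k}\mathfrak P=\fp}\psi(\mathfrak P)\Big)=\sum_\psi b_\psi L(s,\psi)\mathcal E_\psi(s).
\]
Here $\psi$ runs over the $O(E^Ah(F))$ quadratic characters of $G_F$ unramified outside $\fe\infty$. The number $b_\psi$ is the transform of $\mathbf 1_\Xi$ at $\psi$, so $b_\psi\ll E^A$. Each Euler product has Dirichlet coefficients $O(j^\ve)$ at $j^{-s}$. The function $\mathcal E_\psi(s)$ is holomorphic and $O(\N(\fe\fq)^\ve)$ for $\Re s\ge3/4$. Only $\psi=1$ gives a pole at $s=1$. Let $c_F$ be the residue of the whole series there. Its lower bound follows from the Brauer--Siegel theorem.

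For (1), apply Perron's formula to each $\psi$, truncated at height $T\le R$, and move the contour to $\Re s=3/4$. By the convexity bound, the error for each $\psi$ is
\[
\ll E^AR^\ve(R/T+R^{3/4}\N\fq^{1/8}T^A).
\]
Since $\N\fq^{1/8}\le R^{1/6}$, it suffices to take $T$ a small power of $R$.

For (2) we may assume that $R\le Q$, by (1) and Lemma \ref{lem:h}. The representation $\Ind_F^k\psi$ is either irreducible, or the sum of a character and an irreducible dihedral representation. Let $\pi$ be its constituent of dimension $2$ or $3$. It is cuspidal automorphic by \cite{JL70,JPSS79}, and has analytic conductor $O(E^AQ)$. The field $F$ embeds in the field cut out by $\pi$, and $\psi$ occurs in $\pi|_{G_F}$. So each $\pi$ arises from $O(1)$ pairs $(F,\psi)$.

By \cite[Theorem 1.2]{TZ21}, the $L$-functions of the normalized cuspidal representations of $\GL_j(\bA)$ with analytic conductor at most $C$ have in total
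\[
O\big((CT^{[k:\Q]})^{10^7j^4(1-\sigma)}\big)
\]
zeros with $\Re s>\sigma$ and $|\Im s|\le T$. So there is a fixed $0<\delta_1<1/8$ such that, for all but $O(E^AQ^{1/2})$ pairs $(F,\psi)$, the function $L(s,\pi)$ has no zero with $\Re s>1-2\delta_1$ and $|\Im s|\le Q+2$.

For the nonexceptional pairs, the Borel--Carath\'eodory and three circles theorems give $L(s,\pi)\ll(EQ)^\ve$ for $\Re s\ge1-\delta_1$ and $|\Im s|\le Q$. If there is a one-dimensional constituent, it restricts to $\psi$ on $G_F$ and so is unramified outside $\fe\infty$. We bound its $L$-function by convexity. Moving the contour to $\Re s=1-\delta_1$ gives an error
\[
\ll E^AQ^\ve(R/T+R^{1-\delta_1}T^A)\ll E^AQ^\ve R^{1-\delta}
\]
for a suitable small power $T$ of $R$. There are $O(E^AQ^{1+\ve})$ pairs by Lemma \ref{lem:h}. The exceptional pairs contribute $O(E^AQ^{1/2+\ve}R)$ trivially, and this is acceptable because $R\le Q$.
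\end{proof}

\section{Counting algebraic tori over \texorpdfstring{$k$}{k}}\label{sec:tori}

\subsection{Upper bounds for simple tori}

\begin{lemma}\label{lem:cond}
Let $H$ be irreducible of dimension at most $3$. The conductors of the surjections $G_k\to H$ form a well distributed multiset.
\end{lemma}

\begin{proof}
Each isomorphism class of representations arises from $O(1)$ surjections. If $H$ is abelian, each conductor $\ff$ occurs $O(\N\ff^\ve)$ times. For $H=S_3$ use Lemma \ref{lem:tail}.

For $H=D_6$, write $\rho=\eta\otimes\rho_F$, where $\eta$ is a quadratic character and $\rho_F$ is the standard representation of a cubic extension $F$. Away from $6$ we have $\ff(\rho)=\fd_F\fs^2$, where $\fs$ is the product of the primes ramified in $\eta$ but not in $F$. Given $F$ and $\fs$, there are $O(C(\rho)^\ve)$ choices of $\eta$. Apply Lemmas \ref{lem:tail} and \ref{lem:wd}.

In the remaining cases, $\rho\cong\Ind_F^k\chi$ with $[F:k]\le3$ and $\chi$ quadratic. Then $\ff(\rho)=\fd_F\fa$ with $\fa=\N_{F/k}\ff(\chi)$. Given $F$ and $\fa$, there are $O(h(F)\N\fa^\ve)$ choices of $\chi$. Apply Lemmas \ref{lem:h} and \ref{lem:wd}.
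\end{proof}

\subsection{Asymptotics for simple tori}

Let $(H,W)$ be one of the pairs (I)--(III) of Section \ref{sub:groups}. Let $b\in\{1,2\}$ be the number of $H$-classes of reflections in $W$. Fix a surjection $\bar\rho:G_k\to H/W$ unramified outside $\fe\infty$. A \emph{local type} $\tau$ is a choice of an $H$-conjugacy class of homomorphisms $G_{k_v}\to H$ for each $v\mid\fe\infty$. There are $O(E^A)$ local types.

Let $\cS(\bar\rho,\fe,\tau)$ be the set of surjections $\rho:G_k\to H$ which lift $\bar\rho$, have local type $\tau$, and have conductor squarefree away from $\fe$. For such a $\rho$, every nontrivial inertia group at a prime outside $\fe$ is generated by a reflection in $W$.

\begin{proposition}\label{prop:simple}
The numbers $C(\rho)$, for $\rho\in\cS(\bar\rho,\fe,\tau)$, have an expansion of order $b$ with parameter $E$. For each $\bar\rho$ and $\fe$, the top coefficient is positive for at least one $\tau$.
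\end{proposition}

\begin{proof}
The $\fe$-part of $\ff(\rho)$ is determined by $\tau$ and has norm $O(E^A)$. So we may count by the part prime to $\fe$.

\emph{Case (I).} Let $F$ be the degree $m$ extension defined by $\bar\rho$. By Shapiro's lemma, the $W$-conjugacy classes of lifts correspond to the quadratic characters $\chi$ of $G_F$, with $\rho\cong\Ind_F^k\chi$. Each class contains $2^{m-1}$ lifts. The local type amounts to a set $\Xi$, which is nonempty for some $\tau$. If $\fr\ne1$, the image of $\rho$ contains the sign change in one coordinate, so $\rho$ is surjective. Only $O(E^Ah(F))$ lifts have $\fr=1$. Here $\fq=1$ and $h(F)\ll E^A$, so Proposition \ref{prop:quad}(1) gives the result.

\emph{Case (II).} View $\bar\rho$ as a character with values in $\{\pm1\}$. The lifts are the maps $\rho=\bar\rho\otimes\rho'$ with $\rho':G_k\to S_d$. If $\rho$ is surjective, then so is $\rho'$. The converse holds if $\rho'$ ramifies at a prime outside $\fe$, since then the image of $\rho$ contains a transposition and all its conjugates. This excludes only $O(E^A)$ surjections $\rho'$. A local type compatible with $\bar\rho$ amounts to a choice of $\Sigma$. Each field gives $d!$ surjections $\rho'$, and Theorem \ref{thm:fields}(1) applies.

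\emph{Case (III).} Let $\fq$ and $\fr$ be the products of the primes outside $\fe$ whose inertia lies in the first and the second class of reflections, ordered as below. We apply Lemma \ref{lem:two} to the pairs $(\N\fq,\N\fr)$. Lemma \ref{lem:cond} gives $M(2,2)\ll E^A$. Besides \eqref{eq:r1} and \eqref{eq:r2}, we will check that
\begin{equation}\label{eq:pos}
\sum_\tau\alpha_\tau(Q)\gg_\fe Q^{-\ve}
\end{equation}
for large $Q$. Since $\alpha_\tau(Q)=c_\tau+O_\fe(Q^{-\delta})$, this forces some $c_\tau$ to be positive.

(a) Let $H=D_6=S_3\times\{\pm1\}$. The second class consists of the transpositions in $S_3$, and the first consists of their negatives. Write $\rho=\eta\otimes\rho_F$ with $\eta\ne1$. The type $\tau$ prescribes the components of $\eta$ and the completions $\Sigma$ of $F$ at $\fe\infty$. The ideal $\fq$ is the part of $\ff(\eta)$ prime to $\fe$, and each $\fq$ arises from $O(1)$ characters $\eta$.

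The conductor of $\rho$ is squarefree away from $\fe$ exactly when $\fd_F$ is and $\fq\mid\fd_F$. In that case $D_F=D_\Sigma\N\fq\N\fr$, where $D_\Sigma\ll E^A$ depends only on $\Sigma$. The map $\rho$ is surjective unless $\eta=\det\rho_F$, which forces $\fr=1$. Therefore
\[
M(Q,R)=6\sum_{\eta:\ \N\fq\le Q}N_3(D_\Sigma\N\fq\,R;\Sigma,\fq)+O(E^AQ).
\]
Apply Theorem \ref{thm:fields}(2) with $X=D_\Sigma QR$ and $\delta<1/2$. It covers all these $\fq$ when $R\ge Q^\theta$, where
\[
\theta=\frac{1-2\delta}{1+2\delta}<1 .
\]
This proves \eqref{eq:r1}, with $Q\alpha(Q)=6D_\Sigma\sum_\eta\N\fq\,c(\Sigma,\fq)$. As $\tau$ varies there are $\gg Q$ characters $\eta$, which gives \eqref{eq:pos}. The automorphism exchanging the two classes of reflections turns \eqref{eq:r1}, for another local type, into \eqref{eq:r2} with $\theta'=1/\theta$. The two ranges overlap because the level of distribution exceeds $1/2$.

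(b) Let $H=C_2\wr S_m$ with $m=2$ or $3$. The second class consists of the sign changes in one coordinate. Sort the $\rho$ by their projections $\rho':G_k\to S_m$, and let $F$ be the field defined by $\rho'$. Then $\fq$ and $\fr$ have the same meaning as in Section \ref{sec:quad}. Arguing as in Case (I) and using Lemma \ref{lem:h}, we get
\[
M(Q,R)=2^{m-1}\sum_{\rho':\ \N\fq\le Q}N_F(R)+O(E^AQ^{1+\ve}).
\]
Put $Q\alpha(Q)=2^{m-1}\sum_{\rho'}c_F$. For $m=2$, Proposition \ref{prop:quad}(1) gives \eqref{eq:r1} with $\theta=3/4$. For $m=3$, Proposition \ref{prop:quad}(2) gives \eqref{eq:r1} for every fixed $\theta>0$, with a saving depending on $\theta$. By Cases (I) and (II) there are $\gg_\fe Q$ fields $F$, so \eqref{eq:pos} holds.

For $m=2$, symmetry again gives \eqref{eq:r2}, with $\theta'=4/3$. For $m=3$ we use the decomposition $H=S_4\times\{\pm1\}$. The first class consists of the transpositions in $S_4$. So the projection of $\rho$ to $\{\pm1\}$ is unramified outside $\fe\fr\infty$. Fix $\fr$, this projection, and the local type at $\fr$. There are $O((ER)^A)$ choices with $\N\fr\le R$. For each choice, Case (II) with $\fe\fr$ in place of $\fe$ counts the $\rho$ with $\N\fq\le Q$. Summing, we find
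\[
M(Q,R)=\beta(R)QR+O((ER)^AQ^{1-\delta})
\]
for some function $\beta$. This is \eqref{eq:r2} for a small $\theta'>0$, and we take $\theta=\theta'/2$.
\end{proof}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
Let $H\le\GL_n(\Q)$ be admissible. Then $S(X;H)=XP(\log X)+O(X^{1-\delta})$, where $P=0$ if $b_1(H)=0$, and $P$ has degree exactly $b_1(H)-1$ otherwise. By \eqref{eq:sur}, the same holds for $N^{\tor}_{k,n}(X;H)$ when $H\le\GL_n(\Z)$.
\end{theorem}

\begin{proof}
Decompose $\Q^n$ into irreducible summands, and let $H_i$ be the image of $H$ on the $i$-th summand. Let $W$ be the subgroup generated by the reflections in $H$. A reflection acts nontrivially on exactly one summand. So $W=\prod_iW_i$, where $W_i$ is a normal subgroup of $H_i$ generated by reflections. If $W_i$ contains $b^{(i)}$ classes of reflections of $H_i$, then $b_1(H)=\sum_ib^{(i)}$.

The group $H$ is the full preimage in $\prod H_i$ of $H/W\le\prod H_i/W_i$. Thus a lift to $H$ of a homomorphism $\bar\rho:G_k\to H/W$ is the same as an independent choice of lifts $\rho_i$ of its components $\bar\rho_i$.

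Let $\cS$ be the set of $\rho:G_k\to H$ for which $\bar\rho$ and all the $\rho_i$ are surjective. For $\rho\in\cS$, let $\fe(\rho)$ be the product of the primes which divide $6$, or ramify in $\bar\rho$, or divide some $\sqp(\ff(\rho_i))$. Partition $\cS$ according to $\fe=\fe(\rho)$, the map $\bar\rho$, and the local types $\tau_i$ of the $\rho_i$ at $\fe\infty$.

Each nonempty part is a product $\prod_i\cS(\bar\rho_i,\fe,\tau_i)$. Here a factor with $W_i=1$ means the single map $\bar\rho_i$, whose conductor has norm $O(E^A)$. We have $C(\rho)=\prod C(\rho_i)$. By Proposition \ref{prop:simple} and Lemma \ref{lem:prod}, each part has an expansion of order $b_1(H)$ with parameter $E$.

We check the other hypotheses of Lemma \ref{lem:sum}. Each $H_i/W_i$ is isomorphic to a group in the list of Section \ref{sub:groups}. So by Lemma \ref{lem:cond} there are $O(E^A)$ choices of $\bar\rho$ for each $\fe$, and hence $O(M^A)$ parts with $E\le M$. If $\fp\nmid6$ divides $\ff(\rho)$ exactly once, its inertia group is generated by a reflection, so $\fp\nmid\fe(\rho)$. Thus $\fe(\rho)$ divides $6\sqp(\ff(\rho))$. The conductors of $\cS$ are well distributed by Lemmas \ref{lem:cond} and \ref{lem:wd}, so \eqref{eq:w2} is the required tail bound. We conclude that $\cS$ has an expansion of order $b_1(H)$.

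Suppose that $b_1(H)\ge1$. Since $H/W$ is solvable, a surjection $\bar\rho$ exists by Shafarevich's theorem \cite[(9.6.1)]{NSW08}. Let $\fe$ be the product of the primes which divide $6$ or ramify in $\bar\rho$. Choose the $\tau_i$ with $W_i\ne1$ as in Proposition \ref{prop:simple}. The resulting part has a positive top coefficient, and therefore so does $\cS$.

Finally, the counting function of $\cS$ is $\sum_{H'}S(X;H')$, where $H'$ runs over the subgroups of $H$ which surject onto $H/W$ and onto every $H_i$. Since $H'$ surjects onto every $H_i$, each class of reflections of $H'$ is a full class of $H$. If $H'$ contains all these classes, then it contains $W$ and so equals $H$. Hence $b_1(H')<b_1(H)$ whenever $H'\ne H$. The theorem follows by induction on $|H|$.
\end{proof}

\begin{theorem}\label{thm:total}
Let $n\ge1$. The number of $n$-dimensional tori $T$ over $k$ with $C(T)\le X$ whose simple isogeny factors all have dimension at most $3$ is
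\[
XP_{k,n}(\log X)+O(X^{1-\delta}),\qquad\deg P_{k,n}=n-1 .
\]
For $n\le3$ this number is $N^{\tor}_{k,n}(X)$.
\end{theorem}

\begin{proof}
Sum Theorem \ref{thm:main} over the finitely many conjugacy classes of admissible subgroups of $\GL_n(\Z)$. Each $b^{(i)}$ is at most the dimension of the $i$-th summand, so $b_1(H)\le n$. Equality holds for the group of diagonal matrices. All the leading coefficients are positive, so the sum has degree $n-1$.
\end{proof}

\begin{remark}\label{rmk}
An irreducible finite subgroup of $\GL_m(\Q)$ has at most two classes of reflections. Indeed, it permutes the irreducible components of its reflection subgroup transitively, and an irreducible Weyl group has at most two such classes. It follows that a group $H\le\GL_n(\Z)$ which is not admissible has $b_1(H)\le n-2$. Malle's conjecture for tori predicts that these groups contribute $O(X(\log X)^{n-3})$ in total. Any bound $o(X(\log X)^{n-1})$ for their contribution, together with Theorem \ref{thm:total}, would prove Conjecture \ref{conj}(1) in dimension $n$. Our methods do not give such a bound for $n=4$, where one would have to treat the Weyl group of type $F_4$, among others.
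\end{remark}

\end{document}
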